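\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\RHom}{R\mathcal{H}om}
\newcommand{\rel}{\mathrel{\square}}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{ex}[lem]{Example}

\begin{document}

\title[Betti numbers in analytic families]{Uniform bounds for Betti numbers in non-Archimedean analytic families}
\author{Claude}
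\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14G22; Secondary 14F20, 32B20, 32P05}

\begin{abstract}
Let $K$ be a complete non-Archimedean field of any characteristic, and let $\ell$ be a prime different from its residue characteristic. We prove that the mod $\ell$ \'etale Betti numbers of the geometric fibers of any morphism of compact $K$-analytic spaces are uniformly bounded. No smoothness, properness or algebraicity is assumed, and the base may have any dimension. We deduce uniform bounds for the locally closed fibers of Boolean combinations of images of affinoid spaces, in particular of semianalytic sets. We also prove that, along each line in the parameter space of an affinoid family parallel to a fixed axis, the Betti numbers are constant on the pieces cut out by a bounded number of discs and points. The main tool is an inequality which bounds the stalks of a constructible sheaf on the line by the global cohomology of a tensor construction.
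\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the question of how complicated the members of a non-Archimedean analytic family can be. Throughout, $K$ is a complete, non-trivially valued non-Archimedean field with valuation ring $K^\circ$, and $\ell$ is a prime which is invertible in $K^\circ$. There is no restriction on the characteristic of $K$ or on its degree of imperfection.

Our main result (Theorem \ref{main}) is that for every morphism $X\to S$ of compact $K$-analytic spaces there is a bound $\Gamma$ such that
$$\sum_q\dim H^q_{\text{\'et}}(X_{\bar s},\Z/\ell)\leq\Gamma$$
for every geometric fiber $X_{\bar s}$. The same holds, with compact supports, for the locally closed fibers of a Boolean combination of images of affinoid spaces (Theorem \ref{sub}). This class contains the semianalytic sets and the $D$-semianalytic sets built from strictly convergent series. We also prove a complexity theorem for the loci on which the Betti numbers of an affinoid family take given values (Theorem \ref{complexity}). It implies that over a disc these numbers are locally constant outside a finite set.

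Uniform bounds of this kind were first found for coarser invariants. Lipshitz \cite{Lip} bounded the number of isolated points of the fibers of an affinoid variety, and Bartenwerfer \cite{Bar} bounded their piece number. Both assumed that $K$ has characteristic zero or that $[K:K^p]<\infty$. \c{C}elikler \cite{Cel} extended the bound on the piece number to $D$-semianalytic sets in characteristic zero. He used it to reprove the Complexity Theorem of Lipshitz and Robinson \cite{LR}, which bounds the number of discs and points needed to describe a fiber contained in the line. For such a fiber the complexity essentially counts components and holes, and these are measured by \'etale cohomology. Thus a bound on \'etale Betti numbers is the natural form of the Complexity Theorem in arbitrary dimension. For algebraic families, the corresponding finiteness of the underlying Berkovich homotopy types is due to Hrushovski and Loeser \cite{HL}.

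For a single compact analytic space, the finiteness of \'etale cohomology is a theorem of Berkovich \cite{Ber2}, which Martin \cite{Mar} extended to locally closed semianalytic sets. In families, bounds have come from constructibility theorems for direct images. Huber proved such theorems for smooth morphisms \cite{Hub} and, in characteristic zero, over bases of dimension at most one \cite{Hub2,Hub3}. In arbitrary characteristic he obtained, over such bases, generic constructibility and a theorem for locally algebraic morphisms \cite{Hub4}. Kato \cite{Kat} treats algebraizable morphisms over bases of any dimension, Ito \cite{Ito} proves results uniform in $\ell$ for algebraizable spaces, and Bhatt and Hansen \cite{BH} treat proper morphisms in characteristic zero. These theorems do not cover general analytic families. We know of no published bound for such families in characteristic $p$, even when the fibers are curves. Example \ref{ex} shows the difficulty: the cohomology of a fiber can be governed by a series in $p$-power roots of the parameters of unbounded order.

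We therefore do not try to stratify the base. We remove its coordinates one at a time. A constructible sheaf on the adic line changes rank only at points of rank two, and the Galois groups at those points are prosolvable. This allows us to bound its stalks by the global cohomology of a tensor construction (Theorem \ref{line}). Geometrically, one parameter is traded for an eightfold fiber power and some radii. When only radii remain, we use Gabber's local uniformization and cohomological descent.

This last step follows the method of Berkovich \cite{Ber2}. The use of fiber powers to bound the cohomology of an image is familiar from \cite{GVZ}. The cone studied in Lemma \ref{cone} is modeled on Sato's triangle in microlocal sheaf theory \cite{KS}, and the idea of studying a representation through the invariants of its small tensor powers is that of Larsen's alternative \cite{Katz}. Our bounds depend on $\ell$ and are not effective. For the separated power series used in \cite{Cel,LR} we treat only the equicharacteristic case described in Corollary \ref{separated}.

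Section 2 collects what we need from Huber's theory. Section 3 proves the inequality on the line. Section 4 bounds the cohomology of the sets obtained from fixed analytic functions by varying the radii. These two results are combined in Section 5, and Section 6 contains the complexity theorem.

\section{Preliminaries}

Here we fix notation and recall the facts about adic spaces that will be used; the reference is \cite{Hub}. In this section $K$ is algebraically closed. We write $\Lambda=\Z/\ell$ and ignore Tate twists. All sheaves are \'etale sheaves of $\Lambda$-modules.

A \emph{geometric base} is a pair $(C,C^+)$, where $C$ is a complete algebraically closed extension of $K$ and $C^+\supset K^\circ$ is an open bounded valuation subring. We usually denote it by $C$. The valuation of $C^+$, and the valuation at a point of an adic space, are written $|\cdot|$ and may have higher rank. Every point $y$ has a unique generization $y^\circ$ of rank one, and we write $\|f(y)\|\in\R$ for the absolute value of $f$ at $y^\circ$. Note that $\|f\|<\|g\|$ implies $|f|<|g|$.

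Let $\D$ be the closed unit disc, $P$ the adic projective line, and $P^N$ the product of $N$ copies of $P$. For a locally closed subset $Z$, the constant sheaf on $Z$ extended by zero is $\Lambda_Z$. We put
$$h(Y,\cF):=\sum_q\dim H^q(Y,\cF),\qquad \cF^\vee:=\RHom(\cF,\Lambda).$$
For a locally closed $Z\subset P^N$ over a geometric base we put $b_c(Z):=h(P^N,\Lambda_Z)$.

A sheaf on a quasi-compact space is \emph{constructible} if it is locally constant of finite rank on each member of a finite partition into locally closed constructible sets. Here the constructible sets are the Boolean combinations of quasi-compact open sets. Kernels and images of maps of constructible sheaves are constructible. A \emph{constructible complex} is a bounded complex with constructible cohomology sheaves.

The following results of Huber hold for analytic adic spaces on which $\ell$ is invertible in $\mathcal{O}^+$.

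\smallskip
(H1) If $f$ is proper, or separated and of finite type, then $Rf_!$ commutes with base change and satisfies the projection formula, hence the K\"unneth formula. For proper $f$ we have $Rf_!=Rf_*$. For the projection $\pi:P^N\times T\to T$ we have $R^q\pi_*=0$ when $q>2N$. (\cite[\S\S4.4, 5.4, 5.5]{Hub}.)

(H2) On a quasi-compact, quasi-separated space, cohomology commutes with filtered colimits. The strict localization at a point has the form $\Spa(C,C^+)$, and its \'etale sheaves are the sheaves on its underlying chain of points. Stalks of direct images under quasi-compact, quasi-separated morphisms are computed over strict localizations. (\cite[\S\S2.3, 2.5, 2.6]{Hub}.)

(H3) If $f$ is smooth, separated and quasi-compact, then the functors $R^qf_!$ preserve constructibility. (\cite[Theorem 6.2.2]{Hub}.)

(H4) If moreover $f$ has pure relative dimension $d$, then $(Rf_!\cF)^\vee\simeq Rf_*(\cF^\vee)[2d]$ for every bounded complex $\cF$. (\cite[\S7.5]{Hub}.)

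(H5) A compact strictly $K$-analytic Berkovich space and the associated adic space have the same cohomology. For a locally closed subset $Z$ of the Berkovich polydisc of dimension $N$, the group $H^q_c(Z,\Lambda)$ of \cite{Ber1} equals $H^q(P^N,\Lambda_{Z^\sharp})$, where $Z^\sharp=\{y:y^\circ\in Z\}$. (\cite[\S8.3]{Hub}.)
\smallskip

By (H2), if $U\subset P^N$ is open and $Z_1\supset Z_2\supset\cdots$ are closed with intersection $Z$, then
\begin{equation}\label{limit}
H^q(P^N,\Lambda_{U\cap Z})=\varinjlim H^q(P^N,\Lambda_{U\cap Z_m}),\qquad b_c(U\cap Z)\leq\liminf_m b_c(U\cap Z_m).
\end{equation}

\begin{lem}\label{closure}
Let $j:U\to Y$ be a quasi-compact open immersion, and let $\overline U=\{y:y^\circ\in U\}$ be the closure of $U$. Then $Rj_*\Lambda=\Lambda_{\overline U}$.
\end{lem}
\begin{proof}
The preimage of $U$ in the strict localization at $y$ is empty if $y^\circ\notin U$. Otherwise it is a chain with a closed point, so its cohomology is $\Lambda$ in degree zero. Apply (H2).
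\end{proof}

\begin{defn}
A \emph{box} over a geometric base $C$ is a subset of $\A^N_C$ given by finitely many conditions $|Q_j|\rel_j r_j$. Here $Q_j$ is a polynomial, $r_j\in|C^\times|$, and $\rel_j$ is $\leq$ or $\geq$. We require the conditions to include an upper bound for each coordinate. Thus a box is open and quasi-compact.
\end{defn}

\begin{lem}\label{strict}
Let $Z$ be obtained from a box $U$ by making the inequalities with $j\in J_0$ strict. For $J\subset J_0$ let $U_J$ be the box obtained from $U$ by adding the opposite non-strict inequalities for $j\in J$. Then $b_c(Z)\leq\sum_{J\subset J_0}b_c(U_J)$.
\end{lem}
\begin{proof}
Making one inequality strict removes the open subset on which equality holds. Use the resulting short exact sequence of sheaves and induction on the size of $J_0$.
\end{proof}

Next we recall Huber's compactification \cite[\S5.1]{Hub}. Let $Y$ be a $K$-affinoid space, by which we always mean a strictly affinoid one, with algebra $A$. For a geometric base $C$ put
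$$\overline Y_C:=\Spa(A\widehat\otimes_KC,A^+),$$
where $A^+$ is the integral closure of the ring generated by $C^+$ and the topologically nilpotent elements. This space is proper over $\Spa(C,C^+)$, and its formation commutes with fiber products. Its points with values in a geometric base $(L,L^+)$ over $(C,C^+)$ are the continuous $K$-homomorphisms $A\to L$.

We note three consequences. First, such a point lifts along a morphism $Y'\to Y$ of affinoids if and only if the rank one point of $Y$ below it is in the image of $Y'$. Indeed, a nonzero $L$-affinoid algebra has an $L$-point. Second, if $Y$ is closed in $\D^N$, then $\overline Y_C\to P^N_C$ is a proper monomorphism. Third, $H^q(\overline Y_K,\Lambda)=H^q(Y,\Lambda)$ by Lemma \ref{closure}.

We will also use Deligne's cohomological descent \cite[\S5.3]{Del}, in the following form.

\begin{lem}\label{descent}
Let $g:Y'\to Y$ be proper with image $Z$, and let $g_i:Y'_i\to Y$ be its $(i+1)$-fold fiber power. For every sheaf $\cF$ on $Y$,
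$$\dim H^q(Y,\cF\otimes\Lambda_Z)\leq\sum_{i=0}^q\dim H^{q-i}(Y'_i,g_i^*\cF).$$
If $g$ is a monomorphism, then $H^q(Y,\cF\otimes\Lambda_Z)=H^q(Y',g^*\cF)$.
\end{lem}
\begin{proof}
We claim that the adjunction map $\cF\otimes\Lambda_Z\to Rg_{\bullet*}g_\bullet^*\cF$ is an isomorphism. Both sides vanish outside the closed set $Z$. At a point of $Z$ we may, by (H1), base change to a geometric point $\Spa(L,L^+)\to Y$ which lifts to $Y'$. Then $g$ has a section, which gives a contracting homotopy. The inequality follows from the spectral sequence $E_1^{ij}=H^j(Y'_i,g_i^*\cF)$. If $g$ is a monomorphism, the simplicial space $Y'_\bullet$ is constant.
\end{proof}

\section{Sheaves on the Line}

The aim of this section is to bound the stalks of a constructible complex on $P$ in terms of global cohomology. From now until Theorem \ref{main} we assume that $K$ is algebraically closed and that $|K^\times|=\R_{>0}$.

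Let $Y$ be a smooth projective curve over $K$, viewed as an adic space. Its points have rank one or two. A point $\xi$ of rank two is closed. Its valuation has value group $|K^\times|\times\Z$ and the same residue field as $K$. Let $G_\xi$ be the absolute Galois group of the henselization of the valued field at $\xi$. By ramification theory, $G_\xi$ is an extension of $\prod_{\ell'\neq p}\Z_{\ell'}$ by a pro-$p$ group, where $p$ is the residue characteristic. The latter group is trivial if $p=0$. In particular $G_\xi$ has $\ell$-cohomological dimension one. The cohomology of a bounded below complex supported at $\xi$ is the $G_\xi$-cohomology of its stalk \cite[Proposition 2.3.10]{Hub}.

\begin{defn}
Let $\cG$ be a constructible complex on $Y$ and let $\xi$ have rank two. We denote by $V_\xi(\cG)$ the direct sum of the cohomology groups of the cone of the generization map $\cG_\xi\to\cG_{\xi^\circ}$. This is a finite $G_\xi$-module. We call $\xi$ a \emph{jump} of $\cG$ if $V_\xi(\cG)\neq0$.
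\end{defn}

A \emph{disc} in $P$ is a set $\{|a-\alpha|\leq\rho\}$ or $\{|a-\alpha|<\rho\}$, where $a$ is the coordinate, $\alpha\in K$ and $\rho>0$. The discs generate the Boolean algebra of constructible subsets of $P$; see \cite[\S2.2]{FvdP}. The topological boundary of a disc $E$ is a single point $\xi_E$ of rank two. It is the only point $y$ such that $E$ contains exactly one of $y$ and $y^\circ$. Different discs have different boundary points.

\begin{lem}\label{discs}
i) A constructible complex on $P$ has locally constant cohomology sheaves outside a finite set of points of rank two.

ii) Let $\nu:P\to\Z$ take finitely many values, with constructible level sets and $\nu(\infty)=0$. Then
$$\nu=\sum_E\pm\big(\nu(\xi_E)-\nu(\xi_E^\circ)\big)\mathbf{1}_E,$$
where $E$ runs over the discs and almost all terms vanish.
\end{lem}
\begin{proof}
For (i), remove the boundary points of finitely many discs which describe the strata. The strata then become open. For (ii), note that two discs are nested or disjoint. Hence $\nu$ is an integer combination of indicator functions of discs and of the constant $1$. The constant does not occur, since $\nu(\infty)=0$. Evaluating at $\xi_E$ and $\xi_E^\circ$ gives the coefficient of $\mathbf{1}_E$.
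\end{proof}

The next lemma produces a complex which is supported exactly at the jumps.

\begin{lem}\label{cone}
Let $\cG$ be a constructible complex on $Y$. Then $\cG^\vee$ is bounded. The cone $\cK$ of
$$\cG^\vee\otimes\cG\longrightarrow\RHom(\cG,\cG)$$
has zero stalks at points of rank one. At a point $\xi$ of rank two we have $\bigoplus_qH^q(\cK_\xi)\simeq\End_\Lambda V_\xi(\cG)$ as $G_\xi$-modules.
\end{lem}
\begin{proof}
For bounded $\cF$, the stalk of $\RHom(\cG,\cF)$ at a point is $R\Hom(\cG,\cF)$ computed on the strict localization. Indeed, a constructible sheaf has a left resolution by sheaves $j_!\Lambda$ with $j$ \'etale, quasi-compact and quasi-separated \cite[\S2.7]{Hub}, \cite[\S11]{Zav}. For these sheaves the assertion is (H2) applied to $Rj_*$. At a point of rank one the strict localization is a single point, and the claims follow.

At $\xi$ the strict localization has two points. There $\cG$ is a map of complexes of vector spaces $\alpha:M\to M'$, where $M=\cG_\xi$ and $M'=\cG_{\xi^\circ}$. If $\cF$ corresponds to $N\to N'$, then $R\Hom(\cG,\cF)$ is the total complex of
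$$\Hom(M,N)\oplus\Hom(M',N')\longrightarrow\Hom(M,N').$$
Taking $N=N'=\Lambda$ gives $(\cG^\vee)_\xi\simeq\Hom(M',\Lambda)$. Hence $\cG^\vee$ is bounded and $(\cG^\vee\otimes\cG)_\xi\simeq\Hom(M',M)$. It follows that $\cK_\xi$ is the total complex of
$$\Hom(M',M)\longrightarrow\Hom(M,M)\oplus\Hom(M',M')\longrightarrow\Hom(M,M'),$$
with maps given by composition with $\alpha$. This is $\Hom(\operatorname{cone}\alpha,\operatorname{cone}\alpha)$. The identifications are natural, hence equivariant.
\end{proof}

Biduality for constructible sheaves on rigid spaces is known; see \cite{GW} and \cite[Theorem 25.1]{Sch}. We include the usual argument by global duality in the case that we need.

\begin{lem}\label{bidual}
For a constructible complex $\cG$ on $P$, the map $\cG\to\cG^{\vee\vee}$ is an isomorphism.
\end{lem}
\begin{proof}
Let $g:Y\to P$ be a finite, generically \'etale map from a smooth projective curve. Let $\cC_Y$ be the cone of $g^*\cG\to(g^*\cG)^{\vee\vee}$. It is bounded below, and by Lemma \ref{discs}(i) it is supported at finitely many points of rank two. By (H4), applied twice, the induced map on global cohomology is the map from $R\Gamma(Y,g^*\cG)$ to its double dual. This is an isomorphism, since the cohomology is finite by (H3). Hence $R\Gamma(Y,\cC_Y)=0$.

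Let $\xi\in P$ have rank two. The map $g$ is \'etale near each point $\eta$ above $\xi$, so $R\Gamma(G_\eta,(\cC_P)_\xi)=0$. By Krasner's lemma, every open subgroup of $G_\xi$ contains $G_\eta$ for some choice of $Y$ and $\eta$. Passing to the colimit over open subgroups gives $(\cC_P)_\xi=0$.
\end{proof}

Galois cohomology sees only the invariants of a representation. The special structure of $G_\xi$ allows us to bound the dimension in terms of invariants.

\begin{lem}\label{group}
Let $G$ be a finite group with a normal nilpotent subgroup $H$ of order prime to $\ell$, such that $G/H$ is cyclic. Let $V$ be a finite $\Lambda[G]$-module.

i) If $V'$ is a subquotient of $V$, then $\dim (V')^G\leq\dim V^G$.

ii) If $B\geq1$ and $\dim\End_G(V^{\otimes4})\leq B$, then $\dim V\leq B^B$.
\end{lem}
\begin{proof}
i) Taking $H$-invariants is exact. If $\gamma$ generates $G/H$, then $\dim V^G$ is the dimension of both the kernel and the cokernel of $\gamma-1$ on $V^H$. The first description handles submodules and the second handles quotients.

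ii) We may assume $V\neq0$ and extend scalars to an algebraic closure of $\Lambda$. Put $W=\End(V)$. Then
$$\dim\End_G(W)\leq\dim\End_G(W\otimes W)=\dim\End_G(V^{\otimes4})\leq B.$$
In particular, neither $W$ nor $W\otimes W$ is a direct sum of more than $B$ nonzero submodules.

Let $H=H_0\supset H_1\supset\cdots\supset H_t=1$ be the lower central series, and put $W_i=W^{H_i}$. Averaging shows that $W_{i-1}$ is a direct summand of the $G$-module $W_i$. Since $W_0\neq0$, there are at most $B-1$ indices with $W_i\neq W_{i-1}$. The group $G$ acts on $W_0$ through a cyclic group, and the centralizer of a matrix has dimension at least the size of the matrix. So $\dim W_0\leq B$. It now suffices to prove that $\dim W_i\leq B\dim W_{i-1}$.

Decompose $W_i=\bigoplus_{\chi\in S}W_\chi$ into nonzero eigenspaces for the abelian group $H_{i-1}/H_i$. This group is central in $H/H_i$, so $G$ permutes $S$ through the cyclic group $G/H$. If $O$ is an orbit of a cyclic group, then $O\times O$ consists of $\#O$ orbits. Hence $G$ has at least $\#S$ orbits on $S\times S$. These orbits decompose $W_i\otimes W_i$, which is a direct summand of $W\otimes W$. Therefore $\#S\leq B$.

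Finally, let $m_\tau$ be the multiplicity in $V$ of an irreducible representation $\tau$ of $H_{i-1}$. Then
$$\dim W_\chi=\sum_\tau m_\tau m_{\chi\otimes\tau}\leq\sum_\tau m_\tau^2=\dim W_{i-1}.\qedhere$$
\end{proof}

\begin{thm}\label{line}
Let $\cG$ be a constructible complex on $P$ with $\cG_\infty=0$, and put $\cH=\cG^{\otimes4}$. Let $B\geq1$ be an integer with $2h(P,\cH^\vee\otimes\cH)\leq B$. Then $\cG$ has at most $B$ jumps, and the cohomology of every stalk of $\cG$ has total dimension at most $B^{B+1}$.
\end{thm}
\begin{proof}
By Lemma \ref{bidual}, $\RHom(\cH,\cH)\simeq(\cH^\vee\otimes\cH)^\vee$. By (H4), its cohomology has the same total dimension as that of $\cH^\vee\otimes\cH$. So the cone $\cK$ of Lemma \ref{cone}, formed for $\cH$, satisfies $h(P,\cK)\leq B$.

The complex $\cK$ is supported at finitely many points of rank two, so $R\Gamma(P,\cK)=\bigoplus_\xi R\Gamma(G_\xi,\cK_\xi)$. The hypercohomology spectral sequence of each summand degenerates, because $G_\xi$ has $\ell$-cohomological dimension one. Hence
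\begin{equation}\label{sum}
\sum_\xi\dim\End_{G_\xi}V_\xi(\cH)\leq B.
\end{equation}

Let $\alpha$ be the map on total cohomology induced by $\cG_\xi\to\cG_{\xi^\circ}$. The corresponding map for $\cH$ is $\alpha^{\otimes4}$, and there is an exact sequence
$$0\to\operatorname{coker}(\alpha^{\otimes4})\to V_\xi(\cH)\to\ker(\alpha^{\otimes4})\to0.$$
Let $V$ be $\ker\alpha$ or $\operatorname{coker}\alpha$. Then $V^{\otimes4}$ is a subquotient of $V_\xi(\cH)$. Consequently every jump of $\cG$ contributes at least $1$ to \eqref{sum}, which proves the first assertion.

Moreover $\End(V^{\otimes4})$ is a subquotient of $\End V_\xi(\cH)$. Both parts of Lemma \ref{group}, applied to a finite quotient of $G_\xi$, give $\dim V\leq B^B$. So the total dimensions of the stalks of $\cG$ at $\xi$ and $\xi^\circ$ differ by at most $B^B$, and they are equal unless $\xi$ is a jump. Lemma \ref{discs}(ii) gives the second assertion.
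\end{proof}

\section{Uniformization and Varying Radii}

We now fix analytic functions and bound the cohomology of the sets they define, uniformly in the radii. We allow radii of higher rank, since Section 5 will require us to enlarge a polydisc infinitesimally. The polynomial case comes first.

\begin{lem}\label{poly}
Given $N$, $M$ and $e$, there is a constant $c$ with the following property. Over any geometric base, every box $U\subset\A^N$ given by at most $M$ inequalities of degree at most $e$ satisfies $b_c(U)\leq c$.
\end{lem}
\begin{proof}
We may fix the list of relations $\rel_j$. After rescaling the coordinates, $U$ lies in the unit polydisc. After multiplying the polynomials by constants, its inequalities read $|Q_j|\rel_j|w|$, where $w\neq0$ is topologically nilpotent and the coefficients of the $Q_j$ lie in $C^+$.

Let $A=\Z[1/\ell][u][[w]]$, where $u$ is a list of indeterminate coefficients, and give $A$ the $w$-adic topology. Then $T=\Spa(A[1/w],A)$ is a quasi-compact analytic adic space. The universal inequalities define a rational subset $\mathcal{U}$ of the unit polydisc over $T$, and $U$ is the base change of $f:\mathcal{U}\to T$ along a map $\Spa(C,C^+)\to T$. By (H1), $b_c(U)$ is the total dimension of a stalk of $Rf_!\Lambda$. By (H1) and (H3) this complex is constructible, so its stalks are bounded.
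\end{proof}

To pass to analytic functions we use Gabber's weak local uniformization theorem \cite[Expos\'e VII, Th\'eor\`eme 1.1]{ILO}, which says the following. Let $X$ be a quasi-excellent Noetherian scheme and $Z$ a nowhere dense closed subset. Then there is a finite covering $\{X_i\to X\}$ for the alteration topology such that each $X_i$ is regular and the preimage of $Z$ is the support of a strict normal crossings divisor. The $X_i$ are of finite type over $X$, and the covering is refined by a Zariski covering of a scheme which is proper and surjective over $X$ \cite[Expos\'e II, \S3]{ILO}.

\begin{lem}\label{unif}
Let $Y$ be $K$-affinoid and $F_1,\dots,F_M\in\mathcal{O}(Y)$. There is a finite, jointly surjective family of morphisms $Y_i\to Y$ such that

i) each $Y_i$ is defined in a unit polydisc by polynomial equations;

ii) on $Y_i$ each $F_j$ equals $Q_{ij}(1+h_{ij})$, with $Q_{ij}$ a polynomial and $h_{ij}$ topologically nilpotent.
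\end{lem}
\begin{proof}
We may assume that $\mathcal{O}(Y)$ is a domain, and we may discard the $F_j$ which vanish identically. Affinoid algebras are excellent \cite{Kie}. Apply Gabber's theorem to $X=\Spec\mathcal{O}(Y)$ and the zero set of $\prod F_j$. Analytification preserves completed local rings at closed points, and $K$ is algebraically closed. So each $X_i^{\rm an}$ is smooth, and on it the zero set of $\prod F_j$ is a strict normal crossings divisor.

Let $X'\to X$ be proper and surjective, with a Zariski covering which refines $\{X_i\}$. The quasi-compact space $X'^{\,\rm an}$ is covered by finitely many affinoids, each of which maps to some $X_i^{\rm an}$. Their images are quasi-compact. Hence finitely many affinoid open subsets $V$ of the $X_i^{\rm an}$ map jointly onto $Y$.

At a closed point of $\Spec\mathcal{O}(V)$, choose regular parameters $t_1,\dots,t_e$ which include equations of the components of the divisor through that point. On a Zariski neighborhood, the map $t$ is \'etale and each $F_j$ is a unit $u_j$ times a monomial in $t$. After passing to a finite affinoid covering and rescaling $t$, we may assume that this holds on all of $V$ and that $t$ maps $V$ to $\D^e$.

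By the structure of \'etale maps of affinoids \cite[\S1.7]{Hub}, we have
$$\mathcal{O}(V)\simeq K\langle t,z_1,\dots,z_k\rangle/(g_1,\dots,g_k)$$
with $\det(\partial g/\partial z)$ invertible, and a sufficiently small perturbation of $g$ does not change this $K\langle t\rangle$-algebra. So we may take the $g_i$ to be polynomials. Finally, approximate each unit $u_j$ by a polynomial closely enough that their ratio is $1$ plus a topologically nilpotent element.
\end{proof}

\begin{thm}\label{radii}
Let $Y$ be $K$-affinoid, let $F_1,\dots,F_M\in\mathcal{O}(Y)$, and fix relations $\rel_j\in\{\leq,\geq\}$. For a geometric base $C$ and $r\in|C^\times|^M$, put
$$O(r):=\{y\in\overline Y_C:|F_j(y)|\rel_jr_j\text{ for all }j\}.$$
For each $q$, the dimension of $H^q(\overline Y_C,\Lambda_{O(r)})$ is bounded independently of $C$ and $r$.
\end{thm}
\begin{proof}
Suppose first that $Y\subset\D^N$ is defined by polynomials $g_k$, and that $F_j=Q_j(1+h_j)$ as in Lemma \ref{unif}. Then $|F_j|=|Q_j|$ at every point of $\overline Y_C$. So $O(r)$ is the preimage of the open set $U\subset\A^N_C$ given by the conditions $|Q_j|\rel_jr_j$. The image of $\overline Y_C$ in $P^N_C$ is the decreasing intersection of the closed sets
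$$Z_m=\{|z_i|<1+1/m\text{ for all }i,\ \ |g_k|<1/m\text{ for all }k\}.$$
By Lemma \ref{descent} and \eqref{limit}, $h(\overline Y_C,\Lambda_{O(r)})\leq\liminf b_c(U\cap Z_m)$. By Lemmas \ref{strict} and \ref{poly}, the numbers $b_c(U\cap Z_m)$ are bounded independently of $C$, $r$ and $m$.

In general we use induction on $q$, for all $Y$ and $F_j$ at once. Let $Y'$ be the disjoint union of the affinoids given by Lemma \ref{unif}. The map $\overline{Y'}_C\to\overline Y_C$ is proper and surjective. Its fiber powers are the compactifications of the affinoid fiber powers of $Y'\to Y$. The pullback of $\Lambda_{O(r)}$ to each of them is the sheaf of the same kind attached to the pullbacks of the $F_j$. In the inequality of Lemma \ref{descent}, the term $i=0$ is bounded by the first paragraph, and the other terms are bounded by induction.
\end{proof}

\section{Betti Numbers}

Before proving the main theorem, we give an example of the way in which the cohomology of a fiber can depend on the parameters.

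\begin{ex}\label{ex}
Let $K$ have characteristic $p$, let $a_j\to0$ in $K^\circ$, and put $\varphi(x)=\sum_j(a_jx)^{p^j}$. Consider the family of affinoid curves
$$y^p-z^{p-1}y=u\varphi(x)+u'x,\qquad |x|,|y|\leq1,$$
with parameters $z,u,u'\in K^\circ$. For $z\neq0$ put $c=u/z^p$ and $c'=u'/z^p$. The fiber is the Artin--Schreier covering of the disc attached to $c\varphi(x)+c'x$. The term $c(a_jx)^{p^j}$ has the same Artin--Schreier class as $a_jc^{1/p^j}x$, and series of norm less than one have trivial class. So the fiber is disconnected exactly when
$$\Big|c'+\sum_ja_jc^{1/p^j}\Big|<1.$$
The series is the adjoint of $\varphi$ in the sense of Poonen \cite{Poo}.
\end{ex}

We will replace analytic equations by polynomial inequalities. The degrees of the polynomials will be unbounded, and the following definition keeps track of what stays fixed.

\begin{defn}
A \emph{system} $\Sigma$ in the variables $z_1,\dots,z_N$ is a list of pairs $(F_j,\rel_j)$, $1\leq j\leq M$, with $F_j\in K\langle z\rangle$ and $\rel_j\in\{\leq,\geq\}$. We require its first $N$ entries to be the pairs $(z_j,\leq)$.

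An \emph{approximation} $(Q,r)$ of $\Sigma$ consists of polynomials $Q_j$ and real numbers $r_j>0$ such that $Q_j-F_j$ has Gauss norm less than $r_j$. For $j\leq N$ we require $Q_j=z_j$ and $r_j=1$. For $r'\in\R_{>0}^M$ we write $U(Q,r')\subset\A^N_K$ for the box given by the conditions $|Q_j|\rel_jr'_j$.
\end{defn}

The box $U(Q,r)$ is the subset of $\D^N$ given by the conditions $|F_j|\rel_jr_j$. For nearby $r'$, the box $U(Q,r')$ may extend beyond the polydisc on which the $F_j$ converge. In the next lemma the neighborhood of $r$ may depend on the approximation, but the bound does not.

\begin{lem}\label{induction}
Let $\Sigma$ be a system in $N$ variables and let $0\leq n\leq N$. There is a bound $\Gamma$ such that, for every approximation $(Q,r)$ and every $r'$ sufficiently close to $r$, the following hold.

i) For every $s\in K^n$, the fiber over $s$ satisfies $b_c(U(Q,r')_s)\leq\Gamma$.

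ii) If $n\geq1$, $s'\in K^{n-1}$, and $f:U(Q,r')_{s'}\to P$ is the $n$-th coordinate, then $Rf_!\Lambda$ has at most $\Gamma$ jumps.
\end{lem}
\begin{proof}
We use induction on $n$, for all systems at once.

\emph{Case 1: $n=0$.} Apply Theorem \ref{radii} to $\D^N$ and the entries of $\Sigma$. Let $\Gamma$ be the sum of the resulting bounds for $q\leq2N$. Suppose that, for some approximation $(Q,r)$, there are $r'$ arbitrarily close to $r$ with $b_c(U(Q,r'))>\Gamma$.

Let $T$ be the product of the annuli $r_j/2\leq|\lambda_j|\leq2r_j$. The conditions $|Q_j|\rel_j|\lambda_j|$ define a quasi-compact open subset $\mathcal{U}$ of $T\times\A^N$. By (H3), its direct image with compact support on $T$ is constructible. So the set $T'$ of points where the stalk has total dimension greater than $\Gamma$ is constructible. By assumption, $T'$ meets each of the constructible sets
$$T_m=\{(1-1/m)r_j\leq|\lambda_j|\leq(1+1/m)r_j\text{ for all }j\},\qquad m\geq2.$$
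The constructible topology is compact, so $T'$ meets $\bigcap_mT_m$. A geometric point there gives a geometric base $C$ and elements $\lambda_j\in C$ with $\|\lambda_j\|=r_j$. By (H1), the box $U\subset\A^N_C$ given by $|Q_j|\rel_j|\lambda_j|$ satisfies $b_c(U)>\Gamma$.

On $U$ all the coordinates satisfy $\|z_j\|\leq1$, so $U$ lies in the image of $\overline{\D^N}_C$. On $\overline{\D^N}_C$ we have $\|Q_j-F_j\|<r_j$, and hence $|Q_j-F_j|<|\lambda_j|$. The preimage of $U$ is therefore the set $O(|\lambda|)$ of Theorem \ref{radii}. By Lemma \ref{descent} and the vanishing in (H1) we get $b_c(U)\leq\Gamma$, a contradiction.

\emph{Case 2: $n\geq1$.} Write $z=(s',a,x)$, where $s'$ has $n-1$ coordinates, $a$ is a single coordinate, and $x$ has $d=N-n$ coordinates. For $J\subset\{1,\dots,4\}\times\{1,\dots,M\}$ we form a system $\Sigma_J$ in the variables $(s',a,x^1,\dots,x^8)$. It consists, after reordering, of the pairs
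$$(F_j(s',a,x^i),\rel_j),\qquad1\leq i\leq8,\quad1\leq j\leq M,$$
together with the same pairs with the opposite relation for $(i,j)\in J$. Let $\Gamma_J$ be the bound given by induction for $\Sigma_J$ and $n-1$, and put
$$B=1+2\sum_J\Gamma_J.$$
We will show that $\Gamma=B^{B+1}$ works.

Let $(Q,r)$ be an approximation of $\Sigma$. It induces an approximation of each $\Sigma_J$: make the same substitutions in the $Q_j$, and use the radius $r_j$ for every entry coming from $F_j$. Fix $r'$ and $s'$, and put $X=U(Q,r')_{s'}$ and $\cG=Rf_!\Lambda$. By (H3), $\cG$ is constructible. By (H1), its stalk at $\infty$ vanishes and its stalk at $a\in K$ has total dimension $b_c(X_a)$.

Let $X^{(4)}\subset P^{1+4d}$ be the fourfold fiber power of $X$ over $P$, and let $\pi:P^{1+4d}\to P$ be the projection. Put $\cH=\cG^{\otimes4}$. By the K\"unneth formula, (H4) and Lemma \ref{closure},
$$\cH\simeq R\pi_*\Lambda_{X^{(4)}},\qquad\cH^\vee\simeq R\pi_*\Lambda_{\overline{X^{(4)}}}\,[8d].$$
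A second application of the K\"unneth formula gives
$$h(P,\cH^\vee\otimes\cH)=b_c(W),\qquad W=\overline{X^{(4)}}\times_PX^{(4)}\subset P^{1+8d}.$$

For $\theta>1$, let $Z_\theta\subset P^{1+4d}$ be obtained from the description of $X^{(4)}$ as follows. Replace each $|Q_j|\leq r'_j$ by $|Q_j|<\theta r'_j$, and each $|Q_j|\geq r'_j$ by $|Q_j|>r'_j/\theta$. The sets $Z_\theta$ are closed, and they decrease to $\overline{X^{(4)}}$ as $\theta$ decreases to $1$. So \eqref{limit} gives
$$b_c(W)\leq\liminf_{\theta\to1}b_c(Z_\theta\times_PX^{(4)}).$$
Apply Lemma \ref{strict} to $Z_\theta\times_PX^{(4)}$. The boxes which occur are the fibers over $s'$ of the boxes of the induced approximations of the $\Sigma_J$, with radii of the form $r'_j$ or $\theta^{\pm1}r'_j$. When $r'$ is close enough to $r$ and $\theta$ is close enough to $1$, the inductive hypothesis applies to all of them, for every $s'$. Thus $b_c(W)\leq\sum_J\Gamma_J$. Theorem \ref{line} now gives both (i) and (ii).
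\end{proof}

From now on $K$ is again an arbitrary complete, non-trivially valued non-Archimedean field. For a morphism $X\to S$ of Berkovich spaces and $s\in S$, the geometric fiber $X_{\bar s}$ is the fiber over a completed algebraic closure of the residue field of $s$.

\begin{thm}[Uniform Boundedness]\label{main}
Let $X\to S$ be a morphism of compact Hausdorff $K$-analytic spaces. There is a bound $\Gamma$ such that
$$\sum_q\dim H^q(X_{\bar s},\Z/\ell)\leq\Gamma\qquad\text{for all }s\in S.$$
\end{thm}
\begin{proof}
These groups are unchanged by extension of an algebraically closed ground field \cite[Theorem 7.6.1]{Ber1}. The residue fields of the points of $S$ form a set, so they all embed over $K$ into one complete algebraically closed field with value group $\R_{>0}$. We replace $K$ by that field. Then all our spaces are strictly analytic, and it suffices to treat $K$-rational points $s$.

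We may assume that $S$ is affinoid, and then, by a closed embedding, that $S=\D^n$. Cover $X$ by finitely many affinoid domains. Their intersections are compact and separated, so the Mayer--Vietoris spectral sequence reduces us to separated $X$. Applying it once more reduces us to affinoid $X$. Thus we may assume that $X\subset\D^{n+d}$ is the zero set of series $F_1,\dots,F_k$, and that the morphism is the projection to $\D^n$.

For $\varepsilon>0$ put
$$U_\varepsilon=\{z\in\D^{n+d}:|F_i(z)|\leq\varepsilon\text{ for all }i\}.$$
Let $\Sigma$ consist of the coordinates and the $F_i$, all with the relation $\leq$. Polynomials are dense in the Tate algebra, so each $U_\varepsilon$ is the box $U(Q,r)$ of an approximation of $\Sigma$. By Lemma \ref{induction}(i) and (H4), there is a $\Gamma$ with
$$h(U_{\varepsilon,s},\Lambda)=b_c(U_{\varepsilon,s})\leq\Gamma\qquad\text{for all }\varepsilon\text{ and }s.$$
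The closures of the sets $U_{\varepsilon,s}$ in $P^d$ decrease to the image of the compactification of $X_s$. So Lemmas \ref{closure} and \ref{descent}, together with \eqref{limit}, give
\begin{equation}\label{tubes}
H^q(X_s,\Lambda)=\varinjlim_{\varepsilon\to0}H^q(U_{\varepsilon,s},\Lambda).
\end{equation}
A filtered colimit of vector spaces of dimension at most $\Gamma$ has dimension at most $\Gamma$.
\end{proof}

We now pass from analytic spaces to sets defined by inequalities and projections.

\begin{defn}
Let $\mathcal{B}_N$ be the Boolean algebra of subsets of the Berkovich polydisc $\D^N$ generated by the images of morphisms from $K$-affinoid spaces.
\end{defn}

\begin{rem}
The set $\{|f|\leq|g|\}$ is the image of the affinoid $\{f=gz,\ |z|\leq1\}$, so $\mathcal{B}_N$ contains the semianalytic sets.

It also contains the $D$-semianalytic sets of \cite{Cel} which are built from strictly convergent series. Such a set is a finite union of sets of the following form. One takes an affinoid $Y$ whose equations include $g_iz_i=f_i$, where $f_i$ and $g_i$ involve only the variables preceding $z_i$. One removes the locus $Y_0$ on which some $g_i$ vanishes or one of certain specified $z_i$ has absolute value $1$. Then one projects away the $z_i$. A point with a preimage in $Y\setminus Y_0$ has no other preimage in $Y$. So the resulting set is the image of $Y$ minus the image of $Y_0$.
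\end{rem}

\begin{thm}\label{sub}
Let $Z\in\mathcal{B}_{n+d}$. There is a bound $\Gamma$ with the following property. For every complete algebraically closed extension $L$ of $K$ and every $s\in(L^\circ)^n$ such that the fiber $Z_s\subset\D^d_L$ is locally closed,
$$\sum_q\dim H^q_c(Z_s,\Z/\ell)\leq\Gamma.$$
\end{thm}
\begin{proof}
Suppose first that $Z$ is the image of an affinoid $X$. Let $X_i$ be the $(i+1)$-fold fiber power of $X$ over $\D^{n+d}$. The set $Z_s^\sharp$ is the image in $P^d_L$ of the compactification of $X_s$. The fiber powers of this compactification over $P^d_L$ are the compactifications of the $(X_i)_s$. By (H5), Lemma \ref{descent} and the vanishing in (H1),
$$\sum_q\dim H^q_c(Z_s,\Lambda)\leq\sum_{i=0}^{2d}h((X_i)_s,\Lambda).$$
The right side is bounded by Theorem \ref{main}.

In general, let $Z$ be a Boolean combination of images $Z_1,\dots,Z_m$. These are closed sets, and their finite unions and intersections are again images of affinoids. Each atom
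$$A_I=\bigcap_{i\in I}Z_i\setminus\bigcup_{i\notin I}Z_i$$
is the difference of two nested images. So the theorem holds for $A_I$ by the long exact sequence.

Let $E_k$ be the closed set of points lying in at least $k$ of the $Z_i$. Then $E_k\setminus E_{k+1}$ is the disjoint union of its relatively closed subsets $A_I$ with $\#I=k$. Hence, if $Z_s$ is locally closed, $\Lambda_{Z_s}$ has a finite filtration whose graded pieces are the sheaves $\Lambda_{(A_I)_s}$ with $A_I\subset Z$. The sum of the bounds for the atoms is the required bound.
\end{proof}

The bound is uniform in $L$. This allows us to treat some series which converge only on open polydiscs.

\begin{cor}\label{separated}
Let $k\subset K^\circ$ be a field. Let $Z$ be a subset of the polydisc $\{|x_i|\leq1,\ |\rho_j|<1\}$ defined by a Boolean combination of inequalities $|f|\leq|g|$ with $f,g\in k[x][[\rho]]$. Then the conclusion of Theorem \ref{sub} holds for the fibers of $Z$ under any coordinate projection.
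\end{cor}
\begin{proof}
The substitution $\rho=wy$ turns the given series into elements of $k((w))\langle x,y\rangle$. Let $Z'$ be the semianalytic set over $k((w))$ defined by the resulting inequalities and the conditions $|y_j|<1$. Let $\Gamma$ be the bound of Theorem \ref{sub} for $Z'$.

Given a parameter $s$ over $L$, send $w$ to a nonzero element of $L$ with $|w|<1$ and with $|w|$ larger than the absolute values of the $\rho$-coordinates of $s$. This embeds $k((w))$ in $L$. The embedding is isometric once the absolute value of $L$ is replaced by a suitable power, which does not affect cohomology. The set $Z_s\cap\{|\rho_j|<|w|\text{ for all }j\}$ is then a fiber of $Z'$. As $|w|\to1$ these open subsets exhaust $Z_s$, and $H^q_c(Z_s,\Lambda)$ is the colimit of their compactly supported cohomology groups. So $\Gamma$ is also a bound for $Z_s$.
\end{proof}

Treating $t$ as one more parameter of type $\rho$, we see that the corollary applies to all semianalytic sets defined by separated power series over $k((t))$.

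\section{Complexity}

So far we have used only the bound on the stalks in Theorem \ref{line}. The bound on the number of jumps describes how the Betti numbers vary along a line. In this section a \emph{disc} in $K^\circ$ is a set of the form $\{a\in K^\circ:|a-\alpha|\leq\rho\}$ or $\{a\in K^\circ:|a-\alpha|<\rho\}$, with $\alpha\in K^\circ$ and $\rho$ a positive real number.

\begin{thm}\label{complexity}
Let $X$ be $K$-affinoid and let $X\to\D^{n-1}\times\D$ be a morphism. There is a bound $\Gamma$ such that, for each $s\in(K^\circ)^{n-1}$, there are at most $\Gamma$ discs and points in $K^\circ$ with the following property. For every $q$, the function
$$a\longmapsto\dim H^q(X_{\overline{(s,a)}},\Z/\ell)$$
is constant on each atom of the Boolean algebra that they generate.
\end{thm}
\begin{proof}
A disc over an extension field meets $K^\circ$ in a disc or not at all. So we may assume that $K$ is algebraically closed with $|K^\times|=\R_{>0}$. Embed $X$ in $\D^{n+d}$ and define $U_\varepsilon$ as in the proof of Theorem \ref{main}. Fix $s$. For $i\geq1$ let $\cG_i$ be the direct image with compact support of $\Lambda$ under the map $(U_{1/i})_s\to P$ given by $a$. By Lemma \ref{induction}(ii), $\cG_i$ has at most $\Gamma_0$ jumps, where $\Gamma_0$ is independent of $s$ and $i$.

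For $j>i$ the open inclusion gives a map $\cG_j\to\cG_i$. Let $\nu^q_{ij}(y)$ be the rank of the induced map on the cohomology of the stalks at $y$ in degree $2d-q$. This function has constructible level sets and vanishes at $\infty$. It takes the same value at $\xi$ and $\xi^\circ$ unless $\xi$ is a jump of $\cG_i$ or of $\cG_j$. By Lemma \ref{discs}(ii), there are discs $E^1_{ij},\dots,E^{2\Gamma_0}_{ij}$, possibly repeated, such that every $\nu^q_{ij}$ is a linear combination of their indicator functions.

By (H4), for $a\in K^\circ$ the number $\nu^q_{ij}(a)$ is the rank of the restriction map
$$H^q((U_{1/i})_{(s,a)},\Lambda)\longrightarrow H^q((U_{1/j})_{(s,a)},\Lambda).$$
These spaces have bounded dimension, so \eqref{tubes} gives
$$\dim H^q(X_{(s,a)},\Lambda)=\lim_i\lim_j\nu^q_{ij}(a).$$
Choose a non-principal ultrafilter on the positive integers, and let $\mathfrak{u}$ be its product with itself. The iterated limit is the limit along $\mathfrak{u}$.

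Let $E^k$ be the set of $a\in K^\circ$ which lie in $E^k_{ij}$ for $\mathfrak{u}$-almost all $(i,j)$. If $\alpha,\beta\in E^k$ and $|\gamma-\alpha|\leq|\beta-\alpha|$, then $\gamma\in E^k$. So $E^k$ is empty, a point or a disc. Suppose that $a$ and $a'$ lie in the same sets $E^k$. Then for almost all $(i,j)$ they lie in the same discs $E^k_{ij}$, and so $\nu^q_{ij}(a)=\nu^q_{ij}(a')$. Hence their fibers have the same Betti numbers, and $\Gamma=2\Gamma_0$ is the required bound.
\end{proof}

Discs are open and closed in $K^\circ$, so the case $n=1$ gives the following.

\begin{cor}
Let $X$ be $K$-affinoid and let $X\to\D$ be a morphism. The Betti numbers of the geometric fibers are locally constant on $K^\circ$ outside a finite set.
\end{cor}

\begin{rem}
A geometric fiber is nonempty exactly when its $H^0$ is nonzero. So the case $q=0$ of Theorem \ref{complexity} contains the Complexity Theorem of \cite{LR} for images of affinoids, with discs of real radius. Likewise, isolated points are connected components. So the case $q=0$ of Theorem \ref{main} contains the bound of \cite{Lip} for affinoid varieties, with no hypothesis on $[K:K^p]$.
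\end{rem}

\begin{thebibliography}{99}

\bibitem{Bar} W. Bartenwerfer, \emph{Die Beschr\"anktheit der St\"uckzahl der Fasern $K$-analytischer Abbildungen}, J. Reine Angew. Math. 416 (1991).

\bibitem{Ber1} V. Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).

\bibitem{Ber2} V. Berkovich, \emph{Finiteness theorems for vanishing cycles of formal schemes}, Israel J. Math. 210 (2015).

\bibitem{BH} B. Bhatt and D. Hansen, \emph{The six functors for Zariski-constructible sheaves in rigid geometry}, arXiv:2101.09759.

\bibitem{Cel} Y. F. \c{C}elikler, \emph{Parameterized stratification and piece number of $D$-semianalytic sets}, arXiv preprint, 2004.

\bibitem{Del} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974).

\bibitem{FvdP} J. Fresnel and M. van der Put, \emph{Rigid analytic geometry and its applications}, Birkh\"auser, 2004.

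\bibitem{GVZ} A. Gabrielov, N. Vorobjov and T. Zell, \emph{Betti numbers of semialgebraic and sub-Pfaffian sets}, J. London Math. Soc. 69 (2004).

\bibitem{GW} I. Gaisin and J. Welliaveetil, \emph{Constructibility and reflexivity in non-Archimedean geometry}, arXiv:1707.03768.

\bibitem{HL} E. Hrushovski and F. Loeser, \emph{Non-Archimedean tame topology and stably dominated types}, Ann. of Math. Studies 192, 2016.

\bibitem{Hub} R. Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Aspects of Mathematics E30, Vieweg, 1996.

\bibitem{Hub2} R. Huber, \emph{A finiteness result for the compactly supported cohomology of rigid analytic varieties}, J. Algebraic Geom. 7 (1998).

\bibitem{Hub3} R. Huber, \emph{A finiteness result for direct image sheaves on the \'etale site of rigid analytic varieties}, J. Algebraic Geom. 7 (1998).

\bibitem{Hub4} R. Huber, \emph{A finiteness result for the compactly supported cohomology of rigid analytic varieties, II}, Ann. Inst. Fourier 57 (2007).

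\bibitem{ILO} L. Illusie, Y. Laszlo and F. Orgogozo (eds.), \emph{Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque 363--364 (2014).

\bibitem{Ito} K. Ito, \emph{Uniform local constancy of \'etale cohomology of rigid analytic varieties}, arXiv:2008.07794.

\bibitem{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem{Kat} H. Kato, \emph{\'Etale cohomology of algebraizable rigid analytic varieties via nearby cycles over general bases}, arXiv:2011.09880.

\bibitem{Katz} N. Katz, \emph{Larsen's alternative, moments, and the monodromy of Lefschetz pencils}, in Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press, 2004.

\bibitem{Kie} R. Kiehl, \emph{Ausgezeichnete Ringe in der nichtarchimedischen analytischen Geometrie}, J. Reine Angew. Math. 234 (1969).

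\bibitem{Lip} L. Lipshitz, \emph{Isolated points on fibers of affinoid varieties}, J. Reine Angew. Math. 384 (1988).

\bibitem{LR} L. Lipshitz and Z. Robinson, \emph{One-dimensional fibers of rigid subanalytic sets}, J. Symbolic Logic 63 (1998).

\bibitem{Mar} F. Martin, \emph{Cohomology of locally-closed semi-algebraic subsets}, arXiv:1210.4521.

\bibitem{Poo} B. Poonen, \emph{Fractional power series and pairings on Drinfeld modules}, J. Amer. Math. Soc. 9 (1996).

\bibitem{Sch} P. Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.

\bibitem{Zav} B. Zavyalov, \emph{Some foundational results in adic geometry}, arXiv:2409.15516.

\end{thebibliography}

\end{document}
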